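\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{no}[theorem]{Notation}
\newenvironment{remark}{\begin{re}\em}{\end{re}}
\newenvironment{notation}{\begin{no}\em}{\end{no}}
\newcommand\proof{{\noindent\bf Proof.\ }}
\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}
\newcommand\tX{\tilde X}
\newcommand\sH{{\cal H}}
\newcommand\sL{{\cal L}}
\newcommand\sO{{\cal O}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{Bigness of the cotangent bundle and the universal cover of a K\"ahler hyperbolic surface}
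\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A projective manifold $X$ with a large universal cover is expected to have a positive cotangent bundle. Campana and Peternell [CP11] proved this for the determinant: $K_X$ is big if $\chi(\sO_X)\ne0$ and no compact subvariety of positive dimension passes through the general point of the universal cover. For the bundle $\Omega^1_X$ itself, the basic problem is due to Esnault (see [BKT13]).

\vskip .2cm\noindent{\bf Question:} {\it If $\pi_1(X)$ is infinite, is $H^0(X,S^m\Omega^1_X)\neq0$ for some $m>0$?}
\vskip .2cm

\noindent Brunebarbe, Klingler and Totaro [BKT13] showed that the answer is yes when $\pi_1(X)$ has a linear representation with infinite image. Such representations need not exist, even for surfaces [HW26]. Without them one gets sections of $S^m\Omega^p_X$ for some $p$ [BC16], with no control of $p$. For a surface of general type, Bogomolov's Riemann--Roch argument shows that $\Omega^1_X$ is big, i.e.\ that $h^0(S^m\Omega^1_X)$ grows like $m^3$, but it needs $c_1^2>c_2$. Positivity of $\Omega_X^1$ has also been conjectured for aspherical $X$, in the form of nefness; see [LMW21], and [DP23] for surfaces.

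We do not settle Esnault's question in general. We answer it for a class of surfaces defined without reference to representations, curvature or Chern numbers. Following Gromov [Gr91], $X$ is {\it K\"ahler hyperbolic} if some K\"ahler form has a bounded primitive on the universal cover. Such a manifold is projective and of general type.

\begin{theorem}\label{A} Let $X$ be a K\"ahler hyperbolic surface.\\
(1) If $X$ is aspherical, then $\Omega^1_X$ is big.\\
(2) If $\pi_1(X)$ is torsion free and its subgroups of finite index have trivial centre, then $H^0(X,S^m\Omega^1_X)\ne0$ for some $m>0$.
\end{theorem}

The proof applies to other coverings and to degenerate forms. Call a connected Galois covering $\tX\to X$ of a surface {\it hyperbolic} if there are a smooth closed semipositive $(1,1)$-form $\mu$ on $X$, a smooth real $1$-form $\eta$ on $\tX$ and a constant $C$ such that
$$\int_X\mu^2>0,\qquad d\eta=\mu,\qquad i\,\eta^{1,0}\wedge\eta^{0,1}\le C\mu .$$
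A generically finite map from $X$ to a K\"ahler hyperbolic manifold induces such a covering. Since $c_2(X)>0$ for a surface of general type, Theorem \ref{A} is contained in

\begin{theorem}\label{B} Let $X$ be a smooth projective surface of general type with a hyperbolic covering of group $\Gamma$.\\
(1) If $\Gamma$ has a finite classifying space of non-zero Euler characteristic, then $\Omega^1_X$ is big.\\
(2) Suppose that the finite subgroups of $\Gamma$ have bounded order, and that every element of infinite order has infinitely many conjugates. Then $\Omega^1_X$ is big, or $\pi_1(X)$ has a complex linear representation with infinite image. In both cases $X$ carries a non-zero symmetric differential.
\end{theorem}

Both parts come from a statement in the opposite direction: if symmetric differentials are scarce, then $\Gamma$ has nilpotent subgroups which are close to being normal. For a subgroup $\Lambda\subset\Gamma$, let $\lambda(\Lambda)$ be the bottom of the $L^2$-spectrum of the Laplacian on functions on $\tX/\Lambda$. It vanishes if $\Lambda$ has finite index. The commensurator $\Comm(U)$ of a subgroup $U$ consists of the $\gamma\in\Gamma$ for which $U\cap\gamma U\gamma^{-1}$ has finite index in $U$ and in $\gamma U\gamma^{-1}$.

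\begin{theorem}\label{C} Let $X$ be a smooth projective surface of general type with a hyperbolic covering of group $\Gamma$. Suppose that the finite subgroups of $\Gamma$ have bounded order and that $\Omega^1_X$ is not big. Then for every $\varepsilon>0$ there is an infinite finitely generated nilpotent subgroup $U\subset\Gamma$ with $\lambda(\Comm(U))<\varepsilon$.
\end{theorem}

To find these subgroups we work on $Y=(\tX\times\tX)/\Gamma$, which has infinite volume and contains the compact diagonal. The $L^2$ sections of a positive line bundle which vanish to order $t$ along the diagonal are forced to be small on a bounded region. This region defines a finite set $E_t\subset\Gamma$, whose size is bounded by a number of twisted symmetric differentials. When $\Omega^1_X$ is not big, we show that $a^{-1}b\in E_t$ for a fixed proportion of the pairs $(a,b)\in E_t^2$, for many $t$. So $E_t$ is related to an approximate group, and the theorem of Breuillard, Green and Tao [BGT12] applies. The commensurator is then controlled by comparing many values of $t$ at once. Hyperbolicity is used only through a Sobolev inequality (Lemma \ref{sob}).

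Comparing $L^2$ sections on an infinite covering with their jets along a compact subvariety is the method of Napier and Ramachandran [NR98], which builds on Nori's work [No83]. The integrations by parts in Lemma \ref{sob} are modelled on [Gr91].

\tableofcontents

\section{Sections vanishing along the diagonal}

In this section $X$ is any smooth projective surface, and $\tX\to X$ is any connected Galois covering with infinite group $\Gamma$. We write $a\lesssim b$ if $a\le Cb$, with $C$ depending only on the covering and on data fixed once and for all. We normalise $dd^c$ by $dd^c\log|z|^2=[z=0]$, and usually omit pull-backs.

\begin{notation}
(1) Let $Y=(\tX\times\tX)/\Gamma$, for the diagonal action. This is an infinite covering of $X\times X$. It contains the diagonal $\Delta\simeq X$, with normal bundle $T_X$. The exceptional divisor of the blow-up of $\Delta$ is $P=\bP(\Omega^1_X)$, and we let $\xi$ be its tautological class. Thus $\Omega^1_X$ is big if and only if $\xi$ is big.

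(2) Fix a relatively compact Borel fundamental domain $F\subset\tX$. For $\gamma\in\Gamma$, the {\it cell} $Q_\gamma\subset Y$ is the image of $F\times\gamma F$. The cells form a partition of $Y$. They have equal volume and bounded diameter, and a ball of given radius meets a bounded number of them.

(3) Fix a hermitian ample line bundle $A$ on $X$ with curvature $\omega>0$. We replace it by a power, so that $H=\xi+A$ is ample on $P$ and (\ref{curv}) below holds. The bundle $L=A\boxtimes A$ on $Y$ has curvature $\omega_Y=\omega_1+\omega_2$, where $\omega_i$ comes from the $i$-th factor.

(4) Let $\sH_t$ be the Hilbert space of holomorphic $L^2$ sections of $L$ vanishing to order at least $t$ along $\Delta$. Let $B_t=\sum|s_i|^2$, summed over an orthonormal basis of $\sH_t$. Taking leading terms gives
$$R_j:=\sH_j/\sH_{j+1}\subset H^0(P,j\xi+2A).$$
We put
$$v(t)=\dim\sH_0/\sH_t=\sum_{j<t}\dim R_j .$$

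(5) A function $\varphi$ on $Y$ has a {\it pole of order at least $t$} if $\varphi\le t\log d(\cdot,\Delta)^2+O(1)$ near $\Delta$.
\end{notation}

\begin{lemma}\label{peak} For every $r>0$ there are constants $b>0$ and $C_0\ge1$ with the following properties.
\begin{enumerate}
\item $B_0\ge2b$ on $Y$. In particular $\sH_t\ne0$ for all $t$.
\item Let $t\ge1$, and let $\varphi\le0$ be an $\omega_Y$-psh function with a pole of order at least $C_0t$. If $\sup_{B(y,r)}\varphi\ge-1$, then $B_t(y)\ge2b$.
\end{enumerate}
\end{lemma}

\proof Around $y\in Y$ take a coordinate ball $\{|z|<1\}$ lifted from $X\times X$, and a cut-off function $\chi$ in this ball equal to $1$ near $y$. These choices can be made uniformly in $y$. If $A$ is a high enough power, then
\begin{equation}\label{curv}
\tfrac12\omega_Y+{\rm Ric}\,\omega_Y+4\,dd^c(\chi\log|z|^2)\ge\tfrac14\omega_Y .
\end{equation}
Let $e$ be a holomorphic frame of $L$ on the ball with $|e(y)|=1$ and $|e|\lesssim1$.

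The $\omega_Y$-psh functions $\varphi\le0$ with $\sup_{B(y,r)}\varphi\ge-1$ are bounded in $L^1$ of the coordinate ball, uniformly in $y$. By the uniform version of Skoda's integrability theorem, there is a fixed $\epsilon\in(0,\frac12]$ with $\int_{\supp\chi}e^{-\epsilon\varphi}\lesssim1$. Since $Y$ is complete K\"ahler, the $L^2$ estimates of [De82] give a solution of $\bar\partial u=\bar\partial(\chi e)$ with
$$\int_Y|u|^2e^{-\epsilon\varphi-4\chi\log|z|^2}\lesssim1 .$$
As $\dim Y=4$, this forces $u(y)=0$. Hence $s=\chi e-u$ is holomorphic, $|s(y)|=1$, and
$$\int_Y|s|^2\le\int_Y|s|^2e^{-\epsilon\varphi}\lesssim1 .$$
For $\varphi=0$ this gives the lower bound on $B_0$. Since $Y$ has infinite volume, $\sH_0$ has infinite dimension, and so has $\sH_t$. In (2), take $C_0=2/\epsilon$. Then $|s|^2d(\cdot,\Delta)^{-2(t+1)}$ is integrable near $\Delta$, which has codimension $2$. So $s\in\sH_t$.
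\qed

We can now attach subsets of $\Gamma$ to the spaces $\sH_t$.

\begin{proposition}\label{sets} There are constants $c_0,c_1\in(0,1]$ and, for every integer $t\ge1$, a finite set $E_t\subset\Gamma$ containing $1$ and an $\omega_Y$-psh function $\psi_t\le0$, with $e^{\psi_t}$ continuous, such that:
\begin{enumerate}
\item $|E_t|\lesssim v(t)$, and $\supp\psi_t\subset\bigcup_{\gamma\in E_t}Q_\gamma$.
\item $\psi_t$ has a pole of order at least $c_0t$.
\item On $\{\psi_t>-\Sigma\}$ the function $\psi_t$ is smooth, with $C^2$ norm bounded in terms of $\Sigma$, independently of $t$.
\item If $c_1T\ge t$, then $\psi_T\le-c_1T/t$ on $Q_\gamma$ for all $\gamma\in E_t$.
\end{enumerate}
\end{proposition}

\proof Apply Lemma \ref{peak} with $r-1$ larger than the diameter of every cell. Let $Z_t=\{B_t\le b\}$; this set contains $\Delta$. Let $E_t$ be the set of $\gamma$ for which $Q_\gamma$ meets the $1$-neighbourhood of $Z_t$.

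The function $B_0-B_t$ is the sum of the squared norms of $v(t)$ orthonormal sections, and it is at least $b$ on $Z_t$. By the mean value inequality, its integral over a unit ball centred in $Z_t$ is bounded from below. Its total integral is $v(t)$. Hence $|E_t|\lesssim v(t)$.

Choose a smooth $\rho:Y\to[0,1]$, equal to $1$ near $Z_t$ and supported in its $1$-neighbourhood, with $C^2$ norm $\lesssim1$. By Cauchy's estimates the derivatives of $B_0$ and $B_t$ are bounded independently of $t$. Near $Z_t$ we have $dd^c\log B_t\ge-\omega_Y$, and outside $Z_t$ we have $B_t>b$. So
$$\psi_t=c_0\,\rho\log(B_t/B_0)$$
is $\omega_Y$-psh for a small fixed $c_0$, and (1), (2), (3) hold.

For (4), put $c_1=c_0/C_0$ and $\sigma=c_1T/t\ge1$. Then $\psi_T/\sigma$ is $\omega_Y$-psh with a pole of order at least $C_0t$. By Lemma \ref{peak}, it is less than $-1$ on $B(y,r)$ for every $y\in Z_t$.
\qed

For truncations we fix a smooth convex non-decreasing function $\kappa$, with $\kappa(x)=0$ for $x\le-1$ and $\kappa(x)=x$ for $x\ge1$.

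\section{Surfaces whose cotangent bundle is not big}

We keep the notation of Section 1. In this section and the next, {\it $X$ is of general type and $\xi$ is not big.}

\subsection{An inequality for intersection numbers}

Let $P'\to P$ be a modification with $P'$ smooth and projective. Let $W$ be the component of $P'\times_XP'$ which dominates $X$; it has dimension $4$. A class $D$ on $P'$ has two pull-backs $D_1,D_2$ to $W$. The first half of the next proof adapts the orthogonality estimate of [BDPP13].

\begin{lemma}\label{inter} Let $D$ be a divisor on $P'$ such that $D-A$ is nef and $j\xi+3A-D$ is pseudo-effective for some $j\ge0$. Let $f$ be the degree of $D$ on the general fibre of $P'\to X$, and put
$$a=D\cdot H\cdot A,\qquad m=D^2\cdot A,\qquad\delta=(D_1^2\cdot D_2^2)^{1/2}.$$
Then, with constants independent of $P'$, $D$ and $j$:
\begin{enumerate}
\item $a\lesssim f+1$.
\item $m+D^3+D^2H+DH^2\lesssim1+\min(f^2,\delta)$.
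\end{enumerate}
\end{lemma}

\proof Write $K=K_X$, and fix $c>0$ with $K-cA$ pseudo-effective.

\vskip .2cm\noindent
(A) For rational $x\ge0$, the class $D+x\xi-3A$ is not big, since otherwise $(j+x)\xi$ would be big. It is the difference of the nef classes $N=D+xH$ and $N'=(x+3)A$. Siu's criterion [La04, 2.2.15] therefore gives $N^3\le3N^2N'$. For $x=0$ this reads
\begin{equation}\label{e0} D^3\le9m .\end{equation}
Since $A^3=0$, it gives in general
\begin{equation}\label{e00}(D+x\xi-3A)^3\le3N{N'}^2=3(x+3)^2(f+x)A^2 .\end{equation}
The relation $\xi^2=K\xi-c_2(X)$ shows that
$$D\xi^2=DHK-f\,(AK+c_2(X))\ge ca-Cf .$$
Also $D\xi A\le a$ and $D^3\ge0$. Put $x_0=\max(1,12/c)$. Expanding the left side of (\ref{e00}), we obtain for $x\ge x_0$
\begin{equation}\label{e1}
3x\,D^2\xi+c\,x^2a\le9m+Cx^2(f+x).
\end{equation}

The form $(u,u')\mapsto u\cdot u'\cdot A$ has exactly one positive eigenvalue, by the Hodge index theorem. The class $A$ is isotropic, is not in the kernel, and is orthogonal to $D-fH$. Hence $(D-fH)^2A\le0$, and so $m\le2fa$. Moreover $D^2\xi=D^2H-m\ge-m$. Thus (\ref{e1}) yields $a\lesssim fa/x+f+x$. Taking for $x$ a large fixed multiple of $f+1$ proves assertion (1), and shows that $m\lesssim1+f^2$.

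By (\ref{e1}) with $x=x_0$ we have $D^2H\lesssim m+f+1$. The formula for $D\xi^2$ gives $DH^2\lesssim a+f$. Together with (\ref{e0}), this bounds the left side of assertion (2) by a multiple of $m+f+1$. It remains to prove that $m+f\lesssim\delta$. We may assume $f\ge1$, since $m\le 2fa$.

\vskip .2cm\noindent
(B) On $W$ consider $q(u,u')=D_1\cdot D_2\cdot u\cdot u'$, and write $q(u)=q(u,u)$. This form has at most one positive eigenvalue and is invariant under the exchange of the factors. For classes $u,u'$ on $P'$, the projection formula gives $q(u_1,u_1')=f\,Duu'$. In particular $q(A)=f^2A^2>0$. Anti-invariant classes are orthogonal to $A$, so $q$ is negative semi-definite on them. We have $-q(D_1-D_2)\le2\delta^2$ and
$$-q(H_1-H_2)\le q(H_1+H_2)\le\frac{q(H_1+H_2,A)^2}{q(A)}=\frac{4a^2}{A^2}.$$
By symmetry and the Cauchy--Schwarz inequality,
$$q(D_1,\xi_2)-q(D_2,\xi_2)=\tfrac12\,q(D_1-D_2,H_2-H_1)\lesssim\delta a\lesssim\delta f .$$
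The diagonal of $P\times_XP$ is an effective divisor of class $\xi_1+\xi_2-K$. Therefore
$$cfm\le q(D_1,K)\le q(D_1,\xi_1)+q(D_1,\xi_2)\le2f\,D^2\xi+C\delta f .$$
By (\ref{e1}) with $x=x_0$, we have $2D^2\xi\le cm/2+Cf$. Hence $m\lesssim f+\delta$. Finally $D-A$ is nef, so $\delta^2\ge q(A)=f^2A^2$.
\qed

Suppose $R_j\ne0$. Choose $P'$ on which the moving part $M$ of the linear system $R_j$ is free. Then $D=M+A$ satisfies the assumptions of the lemma, with $f\le j$. Let $\delta_j$ be the corresponding number $\delta$.

\begin{corollary}\label{dim} One has $\dim R_j\lesssim1+\min(j^2,\delta_j)$. In particular $v(t)\lesssim t^3$.
\end{corollary}

\proof The system $R_j$ maps $P'$ onto a non-degenerate subvariety of a projective space of dimension $\dim R_j-1$. Let $e$ be the dimension of this subvariety. If $e=0$, then $\dim R_j=1$. Otherwise its degree is at least $\dim R_j-e$ and at most $M^eH^{3-e}\le D^eH^{3-e}$.
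\qed

\subsection{Counting triangles}

A {\it triangle} in a finite set $E\subset\Gamma$ is a pair $(a,b)\in E^2$ with $a^{-1}b\in E$.

\begin{theorem}\label{tri} There is a constant $C$ such that, whenever $v(t)\ge Ct$ and $c_0T\ge t$, the number of triangles in $E_T$ is at least $v(t)^2/C$.
\end{theorem}

\proof Choose $j<t$ with $\dim R_j\ge v(t)/t$. If $C$ is large, Corollary \ref{dim} gives $t\delta_j\gtrsim v(t)$.

Let $Y_3=\tX^3/\Gamma=Y\times_XY$, with the K\"ahler form $\Omega=\omega_1+\omega_2+\omega_3$. The indices $12$, $13$, $23$ denote pull-back by the three maps $Y_3\to Y$. The function
$$g=\max\big((\psi_T)_{12},(\psi_T)_{13},(\psi_T)_{23}\big)$$
is $\Omega$-psh and has compact support. The sets $F\times aF\times bF$ partition $Y_3$, and such a set meets $\supp g$ only if $(a,b)$ is a triangle in $E_T$. So it suffices to prove
\begin{equation}\label{goal}\int_{\supp g}\Omega^6\gtrsim t^2\delta_j^2 .\end{equation}

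Lift a basis of $R_j$ to sections $s_1,\dots,s_r\in\sH_j$. Choose a non-zero $s_0\in\sH_t$, and let $J\ge t$ be its order along $\Delta$. Since $L^2$ sections are bounded, we may scale them so that the $\omega_Y$-psh functions
$$\alpha=\log\sum_{i=1}^r|s_i|^2,\qquad\beta=\frac tJ\log|s_0|^2$$
are negative. For $R\ge1$ put $\beta^R=\kappa(\beta+R)-R$ and
$$g_R=\tfrac15\big(\alpha_{12}+\alpha_{13}+\beta^R_{12}+\beta^R_{13}\big)\le0 .$$
With $\theta=\omega_Y+dd^c\alpha$ and $\Theta^R=\kappa''(\beta+R)\,d\beta\wedge d^c\beta$, we have
\begin{equation}\label{low}
5(\Omega+dd^cg_R)\ge\theta_{12}+\theta_{13}+\omega_1+\Theta^R_{12}+\Theta^R_{13}.
\end{equation}

Let $\hat Y$ be the blow-up of $Y$ along $\Delta$. Let $P^\circ\subset P$ be the complement of the base locus of $R_j$ and of the zeros of the leading term of $s_0$. Near a point of $P^\circ$, if $w$ is a local equation of $P$ in $\hat Y$, then
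\begin{equation}\label{local}
\alpha=j\log|w|^2+\hbox{smooth},\qquad\beta=t\log|w|^2+\hbox{smooth}.
\end{equation}
Thus $\theta$, restricted to the complement of $P$, extends smoothly across $P^\circ$. On $P^\circ$ it is the pull-back of the Fubini--Study form by the system $R_j$.

The manifold $\hat Y\times_X\hat Y$ is a modification of $Y_3$. It contains $P\times_XP$ as the transversal intersection $\{w_{12}=w_{13}=0\}$. Let $\zeta$ be a continuous function on this manifold with values in $[0,1]$, compactly supported in a neighbourhood of $P^\circ\times_XP^\circ$ on which (\ref{local}) holds for both factors. Using polar coordinates in $w_{12}$ and $w_{13}$, we see that on this neighbourhood
\begin{equation}\label{conv}
\Theta^R_{12}\wedge\Theta^R_{13}\longrightarrow t^2\,[P\times_XP]\qquad(R\to\infty).
\end{equation}

Consider the open set
$$O_R=\{\zeta>0,\ |\beta_{12}+R|<1,\ |\beta_{13}+R|<1\}.$$
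On $O_R$ the three points lie within distance $O(e^{-R/2t})$ of each other in $\tX$. Since $\psi_T$ has a pole of order at least $t$, and $j<t$, we get
$$g\le-R+O(1),\qquad g_R\ge-\tfrac45R-O(1)\qquad\hbox{on }O_R,$$
where $O(1)$ does not depend on $R$. So for large $R$ the bounded $\Omega$-psh function $h=\max(g,g_R,-R)$ equals $g_R$ on $O_R$. It vanishes outside $\supp g$. By Stokes' theorem and (\ref{low}),
$$\int_{\supp g}\Omega^6=\int_{\supp g}(\Omega+dd^ch)^6\ge5^{-6}\int\zeta\,(\theta_{12}+\theta_{13}+\omega_1)^4\wedge\Theta^R_{12}\wedge\Theta^R_{13}.$$
Let $R\to\infty$, using (\ref{conv}), and then let $\zeta$ increase to $1$ on $P^\circ\times_XP^\circ$. The right side tends to $5^{-6}t^2(M_1+M_2+A)^4$. Since
$$16\,(M_1+M_2+A)^4\ge(D_1+D_2)^4\ge\delta_j^2,$$
this proves (\ref{goal}).
\qed

\section{The covering group}

Besides the assumptions of Section 2, we now suppose that {\it the covering is hyperbolic}, with forms $\mu$ and $\eta$ as in the introduction.

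\subsection{A Sobolev inequality}

\begin{lemma}\label{sob} Let $\varphi\le0$ be a smooth $\omega$-psh function with compact support on $\tX$. Put $u=-\varphi$ and $\omega_\varphi=\omega+dd^c\varphi$. For every smooth $\vartheta:\tX\to[0,1]$,
$$\int\vartheta\,u^3\mu^2\lesssim\int\vartheta\,u\,\omega_\varphi^2+C'\Vol(\supp u\cap\supp d\vartheta),$$
where $C'$ depends only on bounds for the $C^2$ norms of $\varphi$ and $\vartheta$.
\end{lemma}

\proof Put
$$I_3=\int\vartheta u^3\mu^2,\qquad I_2=\int\vartheta u^2\mu\wedge\omega_\varphi,\qquad I_1=\int\vartheta u\,\omega_\varphi^2 .$$
We write $\equiv$ for equality up to integrals containing $d\vartheta$; these are bounded by the last term in the statement. By Stokes' theorem, the Cauchy--Schwarz inequality and the bound on $\eta$,
$$I_3\equiv-3\int\vartheta u^2du\wedge\eta\wedge\mu\lesssim I_3^{1/2}\Big(\int\vartheta u\,du\wedge d^cu\wedge\mu\Big)^{1/2},$$
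$$I_2\equiv-2\int\vartheta u\,du\wedge\eta\wedge\omega_\varphi\lesssim I_2^{1/2}\Big(\int\vartheta\,du\wedge d^cu\wedge\omega_\varphi\Big)^{1/2}.$$
Integrating by parts once more,
$$2\int\vartheta u\,du\wedge d^cu\wedge\mu\equiv\int\vartheta u^2dd^c\varphi\wedge\mu\le I_2,$$
$$\int\vartheta\,du\wedge d^cu\wedge\omega_\varphi\equiv\int\vartheta u\,dd^c\varphi\wedge\omega_\varphi\le I_1 .$$
Hence $I_3\lesssim I_2\lesssim I_1$, up to the permitted error.
\qed

We shall apply the lemma, in the second variable, to the functions
\begin{equation}\label{trunc}
\varphi_{T,\Sigma}=\kappa(\psi_T+\Sigma+1)-\Sigma-1\qquad(\Sigma\ge1),
\end{equation}
viewed as $\Gamma$-invariant functions on $\tX\times\tX$. They are smooth and $\omega_Y$-psh. They agree with $\psi_T$ where $\psi_T\ge-\Sigma$, and lie in $[-\Sigma-1,-\Sigma]$ elsewhere. Their $C^2$ norms are bounded in terms of $\Sigma$ alone.

\begin{corollary}\label{quad} For large $T$ one has $v(T)\gtrsim T^2$.
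\end{corollary}

\proof Take $\Sigma=c_1T$, $x\in F$ and $\varphi=\varphi_{T,\Sigma}(x,\cdot)$. By Proposition \ref{sets}(4) with $t=1$, we have $\varphi\le-\Sigma$ on $F$. Lemma \ref{sob} with $\vartheta=1$ and Stokes' theorem give
$$\Sigma^3\lesssim\Sigma\int_{\supp\varphi}\omega_\varphi^2=\Sigma\int_{\supp\varphi}\omega^2\lesssim\Sigma\,v(T).$$
\qed

\subsection{Approximate subgroups and their commensurators}

A {\it $k$-approximate subgroup} of $\Gamma$ is a finite symmetric set $G$ containing $1$ such that $G\cdot G$ is covered by $k$ left translates of $G$. We need Tao's non-commutative form of the Balog--Szemer\'edi--Gowers theorem.

\begin{theorem}\label{bsg} For every $c>0$ there is $k$ with the following property. If a finite set $E\subset\Gamma$ has at least $c|E|^2$ triangles, then there are a $k$-approximate subgroup $G$ and $g\in\Gamma$ with $|G|\le k|E|$ and $|E\cap Gg|\ge|E|/k$.
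\end{theorem}

\noindent Indeed, by the Cauchy--Schwarz inequality the equation $a^{-1}b={a'}^{-1}b'$ has at least $c^2|E|^3$ solutions in $E$. So [Ta08, Theorem 5.4] applies to the pair $E^{-1},E$.

Fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$, and the words ``almost all $n$'', refer to this ultrafilter.

\begin{definition} Two sequences $G=(G_n)$ and $G'=(G'_n)$ of $k$-approximate subgroups are {\rm commensurable} if, for almost all $n$, each of $G_n,G_n'$ is covered by a bounded number of left translates of the other. We denote by $\Comm(G)$ the group of all $\gamma\in\Gamma$ for which $(\gamma G_n\gamma^{-1})$ is commensurable with $(G_n)$.
\end{definition}

The following is the main result of this section. It makes no assumption on torsion.

\begin{theorem}\label{approx} Let $X$ be a smooth projective surface of general type with a hyperbolic covering of group $\Gamma$, and suppose that $\Omega^1_X$ is not big. Then there is $k$ such that, for every $\varepsilon>0$, some sequence $G=(G_n)$ of $k$-approximate subgroups of $\Gamma$ satisfies $|G_n|\to\infty$ and $\lambda(\Comm(G))<\varepsilon$.
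\end{theorem}

\proof We normalise the Laplacian by $\Box f=dd^cf\wedge\omega/\omega^2$. Fix a large integer $N$. {\it The constants in $\lesssim$ will not depend on $N$.} We shall find $N$ sequences of approximate subgroups, at different scales, and a function on the corresponding coverings of $X$. Each scale contributes a definite amount to this function, whereas the total mass of its Laplacian stays bounded. For large $N$ this is incompatible with a spectral gap.

\vskip .2cm\noindent
(A) {\it Choice of the scales.} Fix $p\ge1$ with $2^p\ge\max(1/c_0,1/c_1)$, and let $N'=2N+2$. By Corollary \ref{dim} the positive numbers $v(2^j)/8^j$ are bounded. Hence there are powers of two $T_n\to\infty$ such that, with $v_n=v(T_n)$,
\begin{equation}\label{scale}
v(T_n/\sigma)\ge\frac{v_n}{2\sigma^3}\qquad\hbox{for }\sigma=1,2,4,\dots,2^{N'p}.
\end{equation}
Indeed, if the lower limit of $v(2^j)/8^j$ is positive, take a subsequence which attains it. If it is zero, take the successive minima.

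The $N'$ ratios $v(T_n/2^{lp})/v(T_n/2^{(l+1)p})$, $0\le l<N'$, are at least $1$. By (\ref{scale}) their product is at most $16^{N'p}$. So at least $N$ of them, with $l\ge1$, are at most $16^{2p}$. After passing to a subsequence, the corresponding numbers $2^{lp}$ do not depend on $n$. Call them $\sigma_1<\dots<\sigma_N$.

Apply Theorem \ref{tri} with $T=T_n/\sigma_i$ and $t=T/2^p$; its assumptions hold for large $n$, by Corollary \ref{quad}. The set $E_{T_n/\sigma_i}$ then has $\gtrsim v(T_n/\sigma_i)^2$ triangles and $\lesssim v(T_n/\sigma_i)$ elements. By Theorem \ref{bsg} there are $k$-approximate subgroups $G_{i,n}$, with $k$ independent of $N$, and sets $S_{i,n}\subset E_{T_n/\sigma_i}$, each contained in a right translate of $G_{i,n}$, such that
\begin{equation}\label{size}
v_n/\sigma_i^3\lesssim|S_{i,n}|\le|G_{i,n}|\lesssim v_n .
\end{equation}
In particular $|G_{i,n}|\to\infty$. We now drop the index $n$ from sets and functions. For a sequence $S$ of finite sets, we put $m(S)=\lim|S_n|/v_n$.

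\vskip .2cm\noindent
(B) {\it Separating the commensurability classes.} Let $\sL$ be the countable set of commensurability classes of the sequences $\gamma G_i\gamma^{-1}$, where $\gamma\in\Gamma$ and $1\le i\le N$. The group $\Gamma$ acts on $\sL$ by conjugation. Fix a word length $|\cdot|$ on $\Gamma$. For $\ell\in\sL$ and $R\in\mathbb N$, put
$$S_\ell^R=\bigcup\big\{\gamma S_i\gamma'\ :\ |\gamma|\le R,\ |\gamma'|\le R,\ \gamma G_i\gamma^{-1}\in\ell\big\}.$$
These sets increase with $R$, and
\begin{equation}\label{equi}
\gamma S^R_\ell\subset S_{\gamma\ell}^{R+|\gamma|},\qquad S^R_\ell\,\gamma\subset S_\ell^{R+|\gamma|}.
\end{equation}
We claim that
\begin{equation}\label{disj}
m(S^R_\ell\cap S^R_{\ell'})=0\qquad\hbox{for }\ell\ne\ell' .
\end{equation}
Otherwise there are conjugates $G\in\ell$ and $G'\in\ell'$ of the $G_i$, and a sequence $Z$ with $m(Z)>0$, contained in a right translate of $G$ and in a right translate of $G'$. Then $|GZ|/|Z|\le k|G|/|Z|$ is bounded for almost all $n$. Choose a maximal family of disjoint sets $gZ$ with $g\in G$. It shows that $G$ is covered by a bounded number of left translates of $ZZ^{-1}\subset G'G'$, hence of $G'$. By symmetry $G$ and $G'$ are commensurable, a contradiction.

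Fix a smooth $\tau\ge0$ with compact support on $\tX$ such that $\sum_\gamma\tau(\gamma^{-1}z)=1$. Put
$$\vartheta^R_\ell(z)=\sum_{\gamma\in S^R_\ell}\tau(\gamma^{-1}z).$$
These functions have bounded $C^2$ norms. By (\ref{equi}) there is a fixed $r_0$ such that $\vartheta^R_\ell=1$ near $\gamma F$ for $\gamma\in S_\ell^{R-r_0}$, and $\vartheta^R_\ell=0$ near $\gamma F$ for $\gamma\notin S_\ell^{R+r_0}$.

Let $\varphi=\varphi_{T_n,\sigma_N}$ be as in (\ref{trunc}), and let $E=E_{T_n}$. For $x\in\gamma F$, the support of $\varphi(x,\cdot)$ lies in $\gamma EF$. The numbers $m(\gamma E\cap S^R_\ell)$ increase with $R$ and are bounded by $m(E)<\infty$. Therefore
\begin{equation}\label{layer}
\lim_{R\to\infty}m\big(\gamma E\cap(S_\ell^{R+r_0}\setminus S_\ell^{R-r_0})\big)=0 .
\end{equation}
Below we divide by $v_n$, take the limit in $n$, and then let $R\to\infty$. The $C^2$ norm of $\varphi$ is bounded independently of $n$. So, by (\ref{layer}), all terms containing a derivative of $\vartheta^R_\ell$ disappear in this process, as long as $x$ stays in a compact set.

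\vskip .2cm\noindent
(C) {\it The energy functions.} On $\tX\times\tX$, with points $(x,z)$ and first projection $\pi$, put
$$u=-\varphi,\qquad\omega_\varphi=\omega_Y+dd^c\varphi,\qquad\Xi=\omega_\varphi^2+\omega_\varphi\wedge\omega_Y+\omega_Y^2 .$$
Define non-negative functions $e^R_\ell$ and $\nu^R_\ell$ on $\tX$ by
$$e^R_\ell=\frac1{v_n}\,\pi_*\big(\vartheta^R_\ell(z)\,u\,\Xi\big),$$
$$\nu^R_\ell\,\omega^2=\frac1{v_n}\,\pi_*\big(\vartheta^R_\ell(z)\,{\bf 1}_{\supp\varphi}\,(\omega_\varphi^3+\omega_Y^3)\wedge\omega_1\big).$$
They are bounded by a constant $C_N$, independent of $n$, $R$ and $\ell$, and the same bound holds with $1$ in place of $\vartheta^R_\ell$. Take their weak-$*$ limits in $n$, and then the increasing limits in $R$. We obtain functions $e_\ell,\nu_\ell\in L^\infty(\tX)$. By (\ref{equi}),
$$e_{\gamma\ell}(\gamma x)=e_\ell(x),\qquad\nu_{\gamma\ell}(\gamma x)=\nu_\ell(x).$$
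Let $n_\ell$ be the number of indices $i$ with $G_i\in\ell$, so that $\sum n_\ell=N$. We claim:
\begin{equation}\label{three}
|\Box e_\ell|\le\nu_\ell,\qquad\sum_\ell e_\ell\le C_N,\qquad\sum_\ell\int_F\nu_\ell\,\omega^2\lesssim1,\qquad\int_Fe_\ell\,\omega^2\gtrsim n_\ell .
\end{equation}

For the first inequality, let $f$ be a test function on $\tX$. The form $\Xi$ is closed, and $dd^c\varphi\wedge\Xi=\omega_\varphi^3-\omega_Y^3$. So, up to terms containing derivatives of $\vartheta^R_\ell$,
$$\int e^R_\ell\,dd^cf\wedge\omega=-\frac1{v_n}\int f(x)\,\vartheta^R_\ell(z)\,(\omega_\varphi^3-\omega_Y^3)\wedge\omega_1 .$$
The right side is at most $\int|f|\,\nu^R_\ell\,\omega^2$ in absolute value. Now pass to the limit.

By (\ref{disj}), in any finite sum over $\ell$ we may bound $\sum\vartheta^R_\ell$ by $1$, with an error which tends to zero in $n$. This gives the second inequality. It also gives the third, since by Stokes' theorem on $Y$
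$$\int_{\supp\varphi}(\omega_\varphi^3+\omega_Y^3)\wedge\omega_1=2\int_{\supp\varphi}\omega_Y^3\wedge\omega_1\lesssim v_n .$$

For the last inequality, let $x\in F$, $R\ge r_0$ and $G_i\in\ell$. On $S_iF$ we have $\vartheta^R_\ell=1$, and $u(x,\cdot)\ge c_1\sigma_i$ by Proposition \ref{sets}(4). The $\sigma_i$ are distinct powers of two, so any sum of their cubes is at most twice its largest term. Hence, by (\ref{size}),
$$\int_{\tX}\vartheta^R_\ell\,u(x,\cdot)^3\mu^2\gtrsim\sum_{i:\,G_i\in\ell}\sigma_i^3|S_i|\gtrsim n_\ell\,v_n .$$
Since $\Xi\ge\omega_\varphi^2$ on the fibres of $\pi$, Lemma \ref{sob} and (\ref{layer}) complete the proof of (\ref{three}).

\vskip .2cm\noindent
(D) {\it Conclusion.} The manifold $X_\sL=(\tX\times\sL)/\Gamma$ is a finite disjoint union of coverings $\tX/\Comm(G_i)$, and $F\times\sL$ is a fundamental domain for it. The functions $e_\ell$ define a function $e$ on $X_\sL$. By (\ref{three}), both $e$ and $\Box e$ are bounded and integrable, hence in $L^2$, and $\|\Box e\|_1\lesssim1$.

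Let $\lambda=\min_i\lambda(\Comm(G_i))$. We may assume $\lambda>0$. Let $f$ be the function equal to $n_\ell$ on $F\times\{\ell\}$, and solve $-\Box w=f$ in $L^2(X_\sL)$. Then $\|w\|_2\le\|f\|_2/\lambda$, and the local elliptic estimates give
$$\|w\|_\infty\lesssim\|w\|_2+\|f\|_\infty\lesssim(1+1/\lambda)\|f\|_2 .$$
Since $X_\sL$ is complete, $\Box$ is self-adjoint on its maximal domain. So
$$\|f\|_2^2\lesssim\int fe=-\int w\,\Box e\lesssim(1+1/\lambda)\|f\|_2 .$$
But $\|f\|_2^2\gtrsim\sum n_\ell^2\ge N$. Thus $\sqrt N\lesssim1+1/\lambda$, and $\lambda<\varepsilon$ once $N$ is large.
\qed

\subsection{Nilpotent subgroups}

To pass from approximate subgroups to subgroups we use [BGT12, Theorem 1.6]:

\begin{theorem}\label{bgt} A $k$-approximate subgroup of any group is covered by $C(k)$ left cosets of a subgroup which, modulo a finite normal subgroup, is nilpotent with rank and step at most $C(k)$.
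\end{theorem}

\noindent Such a subgroup is finitely generated and virtually nilpotent, and its Hirsch length is bounded in terms of $k$.

\vskip .2cm
\noindent{\bf Proof of Theorem \ref{C}.} Let $G=(G_n)$ be given by Theorem \ref{approx}, and put $\Lambda=\Comm(G)$. Consider the integers $h$ such that, for almost all $n$, the set $G_n$ is covered by a bounded number of left cosets of a finitely generated virtually nilpotent subgroup $U_n$ of Hirsch length $h$. Such integers exist by Theorem \ref{bgt}, and we take the smallest one. Since $|G_n|\to\infty$ and the finite subgroups have bounded order, almost all $U_n$ are infinite.

Let $\gamma\in\Lambda$. Then $G_n$ is also covered by a bounded number of left cosets of $\gamma U_n\gamma^{-1}$, and hence of $U_n\cap\gamma U_n\gamma^{-1}$. By minimality this intersection has Hirsch length $h$, so it has finite index in both groups. Thus $\gamma\in\Comm(U_n)$ for almost all $n$.

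Now take a compactly supported function on $\tX/\Lambda$ with Rayleigh quotient less than $\varepsilon$. A connected compact neighbourhood of its support lifts isometrically to $\tX/\Lambda_0$ for some finitely generated $\Lambda_0\subset\Lambda$. So $\lambda(\Lambda_0)<\varepsilon$. Choose $n$ with $U_n$ infinite and $\Lambda_0\subset\Comm(U_n)$. The number $\lambda$ does not increase when the subgroup is enlarged, as one sees by replacing a test function by the square root of the sum of its squares along the fibres. Hence any nilpotent subgroup $U$ of finite index in $U_n$ has the required property.
\qed

\section{Symmetric differentials}

We use the following standard link between the spectrum and the group (compare [Br81]). Suppose that $\lambda(\Lambda)$ is small. By the Poincar\'e inequality, the averages of a suitable test function over the translates of $F$ form a vector in $\ell^2(\Lambda\backslash\Gamma)$ which is almost invariant under a fixed finite generating set of $\Gamma$. A level set of its square is then a finite set $\Phi$ in the Schreier graph $\Lambda\backslash\Gamma$ with $|\partial\Phi|/|\Phi|$ small. Both estimates are uniform in $\Lambda$.

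\subsection{The aspherical case}

\begin{lemma}\label{euler} Suppose that $\Gamma$ has a finite classifying space and that $\chi(\Gamma)\ne0$. Then $\lambda(\Lambda)$ is bounded away from zero as $\Lambda$ ranges over the subgroups all of whose $L^2$-Betti numbers vanish.
\end{lemma}

\proof Let $\tilde Z$ be the universal cover of the classifying space. Choose a lift to $\tilde Z$ of each cell. Then every point of $\Lambda\backslash\Gamma$ determines one lift to $\tilde Z/\Lambda$ of each cell. Given a finite set $\Phi\subset\Lambda\backslash\Gamma$, let $Z$ be the subcomplex of $\tilde Z/\Lambda$ generated by the lifts which belong to $\Phi$. Let $Z'$ be the subcomplex generated by the other lifts. Then $Z\cap Z'$ has $O(|\partial\Phi|)$ cells, and
$$\chi(Z)=\chi(\Gamma)\,|\Phi|+O(|\partial\Phi|).$$
Consider the Mayer--Vietoris sequence of the preimages of $Z$ and $Z'$ in $\tilde Z$, with coefficients in the von Neumann algebra of $\Lambda$ (see [Lu02, Chapter 6] for the dimension theory). The terms belonging to $\tilde Z$ have dimension $b_i^{(2)}(\Lambda)=0$. So the $L^2$-Betti numbers of the preimage of $Z$ are bounded by those of the preimage of $Z\cap Z'$, which are $O(|\partial\Phi|)$. Their alternating sum is $\chi(Z)$. Hence $|\Phi|\lesssim|\partial\Phi|$, uniformly in $\Lambda$ and $\Phi$.
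\qed

\noindent{\bf Proof of Theorem \ref{B}(1).} The group $\Gamma$ is torsion free. All $L^2$-Betti numbers of an infinite nilpotent group $U$ vanish, since $U$ is amenable [CG86]. This vanishing passes from a commensurated subgroup to the ambient group [BFS14, Corollary 1.4], so it holds for $\Comm(U)$. By Lemma \ref{euler}, $\lambda(\Comm(U))$ is bounded away from zero. By Theorem \ref{C}, $\Omega^1_X$ is big.
\qed

\begin{corollary} An aspherical K\"ahler hyperbolic surface with nef cotangent bundle satisfies $c_1^2>c_2$.
\end{corollary}

\proof The class $\xi$ is nef and big, so $c_1^2-c_2=\xi^3>0$.
\qed

\subsection{The general case}

If $\Gamma$ has Kazhdan's property (T), this property replaces Lemma \ref{euler}. Otherwise we use a result of Mok [Mo95] and Korevaar--Schoen [KS97]; see also [Sh00].

\begin{theorem}\label{mok} Let $X$ be a compact K\"ahler manifold whose fundamental group does not have property (T). Then there are a unitary representation of $\pi_1(X)$ on a Hilbert space $V$ and a non-zero closed holomorphic $1$-form on $X$ with values in the associated flat bundle.
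\end{theorem}

\begin{proposition}\label{nonT} Let $X$ be a smooth projective surface of general type. Suppose that $\Omega^1_X$ is not big and that $\pi_1(X)$ does not have property (T). Then $\pi_1(X)$ has a complex linear representation with infinite image.
\end{proposition}

\proof Integrating the form of Theorem \ref{mok}, we get a non-constant holomorphic map $\phi$ from the universal cover to $V$, equivariant for an affine action of $\pi_1(X)$. We may assume that the values of $d\phi$ span a dense subspace of $V$. The action has infinite image, since otherwise $\phi$ would descend to a compact manifold. So it suffices to show that $\dim V\le3$.

The form $d\phi$ defines a section of $\sO_P(1)\otimes V$. Its components generate a coherent ideal sheaf. On a modification $P'$ where this ideal is invertible, $\xi$ is the sum of an effective divisor and a divisor $M$ with a smooth semipositive curvature form $\theta$. Locally $\theta$ is the pull-back of the Fubini--Study form by the map $g$ which sends a tangent direction $[u]$ to the line $\bC\,d\phi(u)\subset V$. Since $\xi$ is not big, $M^3=0$. Apply Lemma \ref{inter}, which does not involve any covering, to $D=jM+A$, and let $j\to\infty$. If $f$ is the degree of $M$ on the general fibre, we obtain
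\begin{equation}\label{last}
M\cdot H\cdot A\lesssim f,\qquad M^2\cdot A\lesssim(M_1^2\cdot M_2^2)^{1/2}.
\end{equation}

If $d\phi$ has generic rank one, then $f=0$. So $M\cdot H\cdot A=0$, which forces $\theta=0$ and $\dim V=1$.

Suppose that $d\phi$ has generic rank two. We use the classical analysis of surfaces with degenerate tangent variety. Let $II$ be the second fundamental form of $\phi$ near a general point. Since $M^3=0$, the map $g$ has rank at most $2$. This means that $II(u,\cdot)$ has rank at most $1$ for all $u$. Expanding $II(u,e_1)\wedge II(u,e_2)=0$ in a basis $e_1,e_2$, we see that all values of $II$ are proportional. Write $II=q\otimes n$, with a quadratic form $q$ and a vector field $n$ along $\phi$ which is not tangent.

Assume first that $q$ is non-degenerate. Modulo the space spanned by $n$ and the tangent plane, the third derivative of $\phi$ is $q(u,u')\,\partial_{u''}n$. It is symmetric in $u,u',u''$, so $\partial_{u''}n$ lies in that space. Hence this $3$-dimensional space is constant, and it equals $V$.

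If $q$ is degenerate, the tangent plane depends on at most one parameter. Then the map $(g,g)$ has rank at most $3$ on $W$, so $M_1^2\cdot M_2^2=0$. By (\ref{last}), $\theta^2\wedge\omega=0$. Since $\theta$ is positive along the general fibre of $P'\to X$, it has rank one. Thus $II=0$ and $\dim V=2$.
\qed

\noindent{\bf Proof of Theorem \ref{B}(2).} Suppose that $\Omega^1_X$ is not big. By Proposition \ref{nonT} we may assume that $\pi_1(X)$, and hence $\Gamma$, has property (T). If $\Lambda$ has infinite index, then $\ell^2(\Lambda\backslash\Gamma)$ has no non-zero invariant vector. So $\lambda(\Lambda)$ is bounded away from zero for such $\Lambda$. By Theorem \ref{C}, some infinite finitely generated nilpotent subgroup $U$ has a commensurator $\Gamma_0$ of finite index. We may assume that $U$ is torsion free.

The group $\Gamma_0$ acts by conjugation on the rational Malcev Lie algebra of $U$. Suppose that this representation has finite image. Its kernel then has finite index in $\Gamma$ and is finitely generated. Each of its generators centralises a subgroup of finite index in $U$. So some element of infinite order has only finitely many conjugates, contrary to our assumption.

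Hence the image is infinite, and induction from $\Gamma_0$ gives a linear representation of $\Gamma$ with infinite image. The last assertion follows from [BKT13, Theorem 0.1]: a compact K\"ahler manifold whose fundamental group has such a representation carries a non-zero symmetric differential.
\qed

\begin{remark} (1) Let $X$ be any K\"ahler hyperbolic surface without symmetric differentials. By Proposition \ref{nonT} and Theorem \ref{approx}, $\pi_1(X)$ has property (T), and it contains an unbounded sequence of $k$-approximate subgroups whose commensurator has finite index. We do not know how to exclude this when the sequence comes from finite subgroups or from the centre.

(2) The restriction to surfaces is essential to the method. In dimension $n$ the analogue of Theorem \ref{tri} produces at most about $t^{3n}$ triangles, while non-bigness of $\Omega^1_X$ only gives $v(t)\lesssim t^{2n-1}$. The inequality $3n\ge2(2n-1)$ holds only for $n\le2$.
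\end{remark}

\end{document}
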